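\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Decomposing sparse pseudorandom graphs by arbitrary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graham and H\"aggkvist generalised Ringel's conjecture by proposing that every tree with $m$ edges decomposes every $2m$--regular graph. We prove this, for fixed $\eps>0$ and large $m$, whenever the nontrivial eigenvalues (in absolute value) and the codegrees of the graph are at most $m^{1-\eps}$. The decomposition is exact, the tree is arbitrary, and the order of the graph is not bounded in terms of $m$. In particular, for $m_0(\eps)\le m\le n^{1-\eps}$, almost every $2m$--regular graph on $n$ vertices is decomposed by every tree with $m$ edges.
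\end{abstract}

\maketitle

\section{Introduction}

A graph $H$ decomposes a graph $G$ if the edges of $G$ can be partitioned into subgraphs isomorphic to $H$. Ringel \cite{ringel} conjectured that each tree with $m$ edges decomposes $K_{2m+1}$. Graham and H\"aggkvist proposed that only the degree of the host graph should matter.

\begin{conjecture}[Graham and H\"aggkvist, see \cite{haggkvist}]\label{conj}
Every tree with $m$ edges decomposes every $2m$--regular graph.
\end{conjecture}

They made the same conjecture for $m$--regular bipartite graphs. Drmota and Llad\'o \cite{DL} showed that almost every tree with $m$ edges decomposes $K_{2m,2m}$. Llad\'o \cite{llado} did the same for the proper blow--ups of $K_{2m+1}$ when $2m+1$ is a prime. Ringel's conjecture was later proved for large $m$ by Montgomery, Pokrovskiy and Sudakov \cite{MPS} and by Keevash and Staden \cite{KS}. The latter authors obtain Conjecture \ref{conj} for quasirandom graphs of fixed positive density.

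Much less is known for sparse hosts. The conjecture holds when the girth of the host exceeds the diameter of the tree, and for certain Cartesian products and Cayley graphs, see \cite{haggkvist,JKW,EVS}. Montgomery, M\"uyesser, Pokrovskiy and Sudakov \cite{MMPS} proved an approximate version for paths, and Ferber and Samotij \cite{FS} found approximate decompositions of random graphs into trees with restricted maximum degree. We know of no exact result for arbitrary trees in sparse hosts that does not assume large girth or an algebraic or product structure.

In this paper we prove Conjecture \ref{conj} for sparse pseudorandom graphs. For a regular graph $G$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ we write $\lambda(G)=\max_{i\ge2}|\lambda_i|$. The main result is as follows.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $m_0$ with the following property. Let $m\ge m_0$ and let $G$ be a $2m$--regular graph with $\lambda(G)\le m^{1-\eps}$ in which any two vertices have at most $m^{1-\eps}$ common neighbours. Then every tree with $m$ edges decomposes $G$.
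\end{theorem}

Since $m_0$ does not depend on the order of $G$, the conjecture follows for almost all regular graphs, with fixed as well as with growing degree.

\begin{corollary}\label{cor:random}
For every $\eps>0$ there is $m_0$ such that, if $m_0\le m=m(n)\le n^{1-\eps}$, then a uniformly random $2m$--regular graph on $n$ vertices is asymptotically almost surely (a.a.s.) decomposed by every tree with $m$ edges.
\end{corollary}

The Theorem also applies to explicit graphs.

\begin{corollary}\label{cor:ram}
For large $m$, every tree with $m$ edges decomposes every nonbipartite $2m$--regular Ramanujan graph without $4$--cycles.
\end{corollary}

The hypotheses of Theorem \ref{thm:main} force $G$ to have at least $m^{1+\eps}$ vertices, so the result complements \cite{KS} and does not contain it. We do not settle Conjecture \ref{conj} in general, nor its bipartite version.

The main difficulty is to use the last edges of $G$. The local exchanges which serve this purpose in dense graphs need short cycles, and $G$ may have none. When the tree $T$ has no vertex of nearly linear degree, we decide in advance which edge of $T$ each edge of $G$ will represent. We do so in such a way that a vertex of $G$ represents only a small proportion of the inner vertices of $T$, but each of them many times. The copies of $T$ which meet at a vertex can then exchange their continuations.

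Exchanges of this kind were used in blow--ups in \cite{llado}. They were also used by Bensmail, Harutyunyan, Le, Merker and Thomass\'e \cite{BHLMT} on the $T$--equitable colourings of Merker \cite{merker}, of which our assignment is a variant. The multiplicity needed in \cite{BHLMT} is exponential in $m$, whereas ours is a small power of $m$ and is obtained in a host of degree $2m$. We also borrow the distinction between many leaves and many bare paths \cite{kriv}, the completion of leaves by an orientation followed by matchings \cite{ABCT}, robustly matchable bipartite graphs \cite{mont}, and the use of the Local Lemma over connected sets \cite{BL}.

Section \ref{sec:tools} collects the probabilistic tools. In Section \ref{sec:layers} we assign the edges of $G$ to those of $T$. In Section \ref{sec:dec} we turn this assignment into a decomposition, and we give a separate argument for trees with a vertex of very large degree. Theorem \ref{thm:main} and its Corollaries are deduced in Section \ref{sec:proofs}.

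\section{Random samples}\label{sec:tools}

In Sections \ref{sec:tools}--\ref{sec:dec} we fix $0<\eps\le1/10$ and take $m$ large. We let $G$ be as in Theorem \ref{thm:main}, with vertex set $V$ of size $n$, and we let $T$ be a tree with $m$ edges. Put
$$
c=m^{1-\eps},\qquad \alpha=\eps/200,\qquad \ell=(\log m)^2 .
$$
Asymptotic notation refers to $m\to\infty$ and is uniform in $G$ and $T$. Implied constants may depend on $\eps$, and $a\lesssim b$ means $a\le\ell^{O(1)}b$. An arc is an edge of $G$ with a direction, and $N(x)$ is the neighbourhood of $x$ in $G$. In a rooted tree $v^-$ is the parent of $v$. For a function $\xi$ on $V$ we write $\xi(X)=\sum_{x\in X}\xi(x)$.

Counting paths of length two gives $2m(2m-1)\le cn$, so that $n\ge m^{1+\eps}$. The eigenvalue bound gives the mixing inequality
\begin{equation}\label{eq:mix}
\Big|\sum_{xy\text{ arc}}\xi(x)\zeta(y)-\frac{2m}{n}\xi(V)\zeta(V)\Big|\le c\|\xi\|_2\|\zeta\|_2 .
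\end{equation}
We use the Chernoff bounds \cite{AS}, mostly in the following form. If $X$ is a sum of independent variables with values in $[0,b]$ then, with probability at least $1-e^{-\ell}$,
\begin{equation}\label{eq:ch}
X\le 2\,\E X+\ell b .
\end{equation}
This follows by bounding $\E e^{X/b}$. It therefore holds for adapted sums too, with $\E X$ replaced by a sum of deterministic bounds on the conditional means.

Since $n$ may be huge, union bounds will be replaced by the next Lemma.

\begin{lemma}\label{lem:lll}
Fix $C\ge1$ and let $m$ be large. Consider finitely many events determined by independent variables, each event having a positive integer size. Suppose that an event of size $s$ involves at most $sm^C$ variables and has probability at most $e^{-s\ell/C}$, and that each variable is involved in at most $m^{Cs}$ events of size $s$. Then with positive probability none of the events occurs.
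\end{lemma}

\begin{proof}
Put $M=m^C$ and give weight $M^{-3s}$ to each event of size $s$. The events sharing a variable with it have total weight at most $sM\sum_{t\ge1}M^{-2t}\le2s/M$. Since $e^{-s\ell/C}\le M^{-3s}e^{-4s/M}$, the general Local Lemma \cite{AS} applies.
\end{proof}

To {\it impose} a property means to include its failure in such a family. If the probability estimate assumes other imposed properties, we include the event that these hold at the vertices concerned while the new property fails.

There will be three kinds of events, and the counting conditions of Lemma \ref{lem:lll} are immediate for each. Most events have size one and involve only variables at bounded distance from some vertex, with $m^{O(1)}$ events for each vertex. When partial copies of $T$ are present, we measure distance after turning each copy into a clique, which keeps all degrees polynomial in $m$. Events of the second kind are indexed by two sets whose union is connected in $G$. They involve variables at bounded distance from this union, and their size is its cardinality. The remaining events are indexed by one or two arbitrary subsets of $V$ and have size $n$.

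\begin{lemma}\label{lem:match}
Let $I$ and $F\subset E$ be sets with $f=|F|\le|I|\le|E|\le2m$. Suppose that some pairs in $I\times E$ are bad, and that each element is in at most $f/10$ bad pairs. Sample the pairs independently with probability $p\ge\ell/(5f)$. Then, with probability $1-e^{-\Omega(\ell)}$, for every $F\subset E'\subset E$ with $|E'|=|I|$ there is a perfect matching between $I$ and $E'$ formed by sampled pairs which are not bad.
\end{lemma}

\begin{proof}
Call a pair usable if it is sampled and not bad. If there is no matching, Hall's theorem gives $A\subset I$ and $B\subset E'$ with $|A|+|B|>|I|$ and with no usable pair between them. If $a=|A|\le f/4$, then $A$ has usable pairs with fewer than $a$ elements of $F$. If $a=|B|\le f/4$, then $B$ has usable pairs with fewer than $a$ elements of $I$. Otherwise we shrink both sets to size $a=\lceil f/4\rceil$. In each case the obstruction is specified by at most $2a$ elements and requires $\Omega(af)$ given pairs to be unsampled. Its probability is thus at most $\sum_{a\ge1}m^{O(a)}e^{-\Omega(a\ell)}=e^{-\Omega(\ell)}$.
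\end{proof}

\section{Layers}\label{sec:layers}

Let $k$ be the least odd integer with $k\ge m^{\alpha/10}$, and let $J=4\lceil200/\alpha\rceil$. The following weights amount to a partition of $V$ into $k$ equal classes, even if $k$ does not divide $n$.

\begin{lemma}\label{lem:weights}
There are functions $\omega_i$ on $V$, $i\in\Z_k$, with integer values in $\{0\}\cup[k/5,k]$, such that $\omega_i$ and $\omega_{i+2}$ have disjoint supports and, for all $i$ and $x$,
$$
\sum_j\omega_j(x)=k,\qquad\omega_i(V)=n,\qquad\omega_i(N(x))=(1+o(1))2m .
$$
\end{lemma}

\begin{proof}
Cut $[0,nk]$ into $n$ intervals of length $k$, and also into $k$ intervals of length $n$. The lengths of the intersections form an $n\times k$ matrix with row sums $k$ and column sums $n$. Each row is either full, meaning that it has a single nonzero entry, or split between two consecutive columns. A column meets at most two split rows.

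Pair each split row with its own full row from the column of its smaller entry. Replace the two rows by their average, rounded so as to preserve all sums. Now all nonzero entries are at least $k/5$, and each column keeps at least $n/k-4$ full rows.

Take $\lfloor n/k\rfloor-4$ disjoint $k$--subsets of $V$. Give to the vertices of each subset one full row from each column, in random order. Give the remaining rows, of which there are fewer than $5k$, to the remaining vertices. The columns are the $\omega_i$. The last property can be imposed by the Chernoff bounds and Lemma \ref{lem:lll}.
\end{proof}

Root $T$ at a vertex which is not a leaf. Let $\hat T$ be obtained from $T$ by replacing some disjoint descending paths of length three, whose inner vertices have degree two, by single edges. We call these edges {\it long}.

A {\it layering} of $G$ assigns to each nonroot vertex $v$ of $\hat T$ a set $H_v$ of directed paths of $G$, called {\it links}. They have length three if $v^-v$ is long and length one otherwise. A link goes from its {\it tail} to its {\it head}, and its {\it body} consists of all its vertices except the tail. We require that the links of all the layers partition the edges of $G$. We also require that each vertex $u$ with children has a weight $w_u\in\{\omega_i:i\in\Z_k\}$ such that every $x\in V$ is
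\begin{itemize}
\item the tail of exactly $w_u(x)$ links of $H_v$, for each child $v$ of $u$, and
\item the head of exactly $w_u(x)$ links of $H_u$, unless $u$ is the root.
\end{itemize}

Among the links of $H_v$ with tail $x$, let $Q_v(x,y)$ be the proportion with head $y$, and let $B_v(x,y)$ be the proportion with $y$ in the body. Both are zero if there are no such links. For $v$ below $u$, let $Q_{u,v}$ be the product of the matrices $Q$ along the path from $u$ to $v$, with $Q_{u,u}$ the identity, and let $B_{u,v}=Q_{u,v^-}B_v$. If $v$ has children then $w_uQ_{u,v}=w_v$, so the column sums of $Q_{u,v}$ are at most $5$.

\begin{lemma}\label{lem:layers}
If $\Delta(T)<m^{1-\alpha}$ then there are a tree $\hat T$ and a layering of $G$ such that:
\begin{enumerate}
\item[(L1)] for $x\ne y$, each layer has $O(\ell)$ links which contain $y$ and have $x$ as tail or head;
\item[(L2)] $Q_{u,v}(x,y)\le\mu:=k^3/n+m^{-10}$ whenever $v$ has children and is at least $J$ levels below $u$;
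\item[(L3)] $\sum_vB_{u,v}(x,y)=O(\ell/k)$ for all $u,x,y$ and $1\le j\le J$, where $v$ runs over the descendants of $u$ which are $j$ levels below it.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=1/(10J)$. The proof has four steps.

\medskip
{\bf Step 1.} Colouring the tree.

If $T$ has at least $\gamma m$ leaves, we declare $r=\lceil\gamma m\rceil$ of them {\it free} and take $\hat T=T$.

Otherwise at least $(1-2\gamma)m$ nonroot vertices have exactly one child, and they form at most $2\gamma m$ paths. These paths contain at least $3\gamma m$ disjoint segments of $J+5$ vertices. Choose an integer $r\in[\gamma m,\gamma m+k]$ such that $k$ divides $m-2r$. In $r$ of the segments replace the lowest three edges by a long edge. In this case there are no free leaves.

The edges of $\hat T$ which are neither long nor incident with a free leaf are {\it ordinary}. Let $m'$ be their number.

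We colour the vertices of $\hat T$, except the free leaves, with $\Z_k$. The upper ends of the long edges are distributed evenly, so that $r_i=r/k+O(1)$ of them get colour $i$. The corresponding lower ends get colour $i+2$. All other colours are independent and uniform.

Let $e_{ij}$ count the ordinary edges from a parent of colour $i$ to a child of colour $j$. Let $d_i$ be the total degree of the vertices of colour $i$, and let $s_i$ count the free leaves with a parent of colour $i$. These variables have variance $O(m\Delta(T))$. As $k^8\ell^2=o(m^\alpha)$, Chebyshev's inequality lets us take all of them within $m/(k^3\ell)$ of their means. In particular
\begin{equation}\label{eq:eij}
e_{ij}=(1+o(1))m'/k^2,
\end{equation}
and $s_i=(1+o(1))r/k$ if there are free leaves.

If there are long edges, we may also assume that each colour appears $\Omega(m/k)$ times in the unused segments. Recolour at most $k$ vertices of odd degree so that all $d_i$ become even. Then recolour $o(m/k^2)$ vertices of the unused segments so that
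\begin{equation}\label{eq:di}
d_i=(2m-4r)/k\quad\text{for every }i,
\end{equation}
which is an even integer. Since $k\Delta(T)=o(m/k^3)$, this is possible and preserves \eqref{eq:eij}.

In both cases we put $w_v=\omega_i$ when $v$ has colour $i$.

\medskip
{\bf Step 2.} The ordinary layers.

A {\it demand} $(g,\xi,\zeta)$ asks for an oriented subgraph of $G$ with outdegrees $g\xi$ and indegrees $g\zeta$. Each ordinary edge $v^-v$ makes the demand $(1,w_{v^-},w_v)$. If there are long edges, each colour $i$ also makes the demands $(r_i,\omega_i,{\bf 1})$ and $(r_i,{\bf 1},\omega_{i+2})$.

Independently give each edge of $G$, with a direction, to at most one demand, in such a way that the arc $xy$ goes to $(g,\xi,\zeta)$ with probability
$$
(1+\gamma/2)\,g\,\xi(x)\zeta(y)/(2m).
$$
By \eqref{eq:eij} the probabilities for one edge add up to $(1+\gamma/2)(1-r/m)+o(1)\le1-\gamma/3$.

We impose that each demand can be met with the arcs it receives. If it cannot, the max--flow min--cut theorem gives sets $X,Y$ in the supports of $\xi,\zeta$ such that fewer than $g(\xi(X)-\zeta(Y))$ of these arcs go from $X$ to $V\setminus Y$. We may assume that $\zeta(Y)\le n/2$, since otherwise we take complements in the supports and reverse the arcs. Passing to a component of $G[X\cup Y]$, we may also assume that $X\cup Y$ is connected. By \eqref{eq:mix}, and since $\zeta(Y)<\xi(X)$, the expected number of such arcs is
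$$
(1+\gamma/2)\,g\,\xi(X)\big(1-\zeta(Y)/n+o(1)\big)\ge g(\xi(X)-\zeta(Y))+\Omega(g\xi(X)).
$$
As $g\xi(X)\ge k|X\cup Y|/10$, the obstruction has probability $e^{-\Omega(k|X\cup Y|)}$, as needed for Lemma \ref{lem:lll}.

For an ordinary edge $v^-v$, let $M_v$ be the adjacency matrix of the arcs given to its demand. We also impose the following properties.
\begin{enumerate}
\item[(a)] Each $X$ with $\gamma n/10\le|X|\le n/2$ is joined to $V\setminus X$ by $\Omega(mn)$ edges given to no demand.
\item[(b)] In $M_v$ each $x$ has at most $2k$ outneighbours, and only $O(\ell)$ of them lie in $N(y)$ for any $y\ne x$.
\item[(c)] The restriction of $M_v-\E M_v$ to any ball of radius $3J$ in $G$ has operator norm at most $\ell\sqrt k$.
\end{enumerate}
Properties (a) and (b) follow from \eqref{eq:mix}, from $k^2c\le m$ and from the Chernoff bounds. For (c) we use the matrix Bernstein inequality \cite[Theorem 1.6]{tropp}. It states that a sum of independent centred $h\times h$ matrices $Z$ of norm at most $2$ has norm at least $t$ with probability at most $2h\exp(-t^2/(2\sigma^2+4t/3))$, where $\sigma^2$ bounds the norms of $\sum\E ZZ^{\top}$ and $\sum\E Z^{\top}Z$. Here there is one summand for each edge, $h=m^{O(1)}$ and $\sigma^2=O(k)$.

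One more property is needed. Fix $u,x,y$ and $2\le j\le J$ such that there is no long edge in the $j$ levels below $u$, and exclude the case $j=2$, $y=x$. For each $v$ which is $j$ levels below $u$, let $q_v$ be row $x$ of the product of the matrices $5M/k$ along the path from $u$ to $v^-$. By (b), the entries of $q_v$ are $O(1/k)$ and $q_v(N(y))=O(\ell/k)$. For the second bound, note that only mass $O(1/k)$ can be at $y$ before the last factor is applied. We impose
\begin{equation}\label{eq:green}
\sum_v\sum_{z\in N(y)}q_v(z)M_v(z,y)=O(\ell),
\end{equation}
where the free leaves are omitted from the sum. To justify this, condition on the arcs given to the first $j-1$ levels below $u$. The other edges remain independent, and $M_v(z,y)=1$ has conditional probability $O(kw_v(y)/m)$. By \eqref{eq:eij} we have $\sum_vw_v(y)=O(m)$. Hence the sum has mean $O(\ell)$, and \eqref{eq:ch} applies.

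Fix an outcome with all these properties and meet every demand. This defines $H_v$ for the ordinary edges, with $Q_v\le5M_v/k$. Let $R$ be the graph of unused edges.

\medskip
{\bf Step 3.} The remaining layers.

Suppose that there are free leaves. Their layers need $s(x)=\sum_is_i\omega_i(x)=r+o(m)$ arcs leaving $x$. The graph $R$ has $rn=s(V)$ edges, and its degrees are $2r+o(m)$ by \eqref{eq:eij}. Every $X$ with $|X|\le n/2$ is joined to its complement by $\Omega(m|X|)$ edges of $R$. This follows from \eqref{eq:mix} if $|X|<\gamma n/10$, and from (a) otherwise. On the other hand $\deg_R-2s$ sums to zero on $V$, so its sum on any set $X$ is $o(m)\min\{|X|,n-|X|\}$. Hence every $X$ spans at most $s(X)$ edges of $R$. By Hall's theorem, $R$ has an orientation with outdegrees $s$.

Let each $z$ distribute its outgoing arcs uniformly at random among the free leaves, giving $w_{v^-}(z)$ of them to $H_v$. A given arc goes to $H_v$ with probability $O(k/m)$, independently for different tails. Thus, with $M_v$ the adjacency matrix of $H_v$, we can impose \eqref{eq:green} for the sum over the free leaves as well.

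Suppose now that there are long edges. By \eqref{eq:di} every degree of $R$ equals
$$
2m-\sum_id_i\omega_i(x)-2r=2r .
$$
By Petersen's theorem $R$ splits into $r$ directed $2$--factors. Give $r_i$ of them to colour $i$. At each vertex, match at random the $r_i$ incoming arcs of the demand $(r_i,\omega_i,{\bf1})$ with the $r_i$ outgoing arcs of these factors. Independently, match the incoming arcs of the factors with the outgoing arcs of the demand $(r_i,{\bf1},\omega_{i+2})$. This produces trails $zabz'$. They are paths, because $\omega_i$ and $\omega_{i+2}$ have disjoint supports.

For a given pair $(z,b)$ or $(a,z')$, the number of paths through it is a sum of independent indicators with mean at most $c/r_i\le1$. For a given pair $(z,z')$, the first matchings produce $O(mc/r_i)=O(kc)$ paths $zab$ with $a\ne z'$ and $b\in N(z')$, by \eqref{eq:ch}. Given these, the number of paths from $z$ to $z'$ is a sum of independent indicators, one for each $b$, with mean $O(kc/r_i)\le1$. We impose that all three kinds of pairs lie on $O(\ell)$ paths.

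Regard the paths as the edges of a bipartite multigraph between tails and heads. Its degrees are $r_i\omega_i$ and $r_i\omega_{i+2}$. Split its vertices into vertices of degree $r_i$ and apply K\"onig's theorem. This gives the layers of the $r_i$ long edges with upper colour $i$, and they satisfy (L1). For the other layers (L1) is trivial.

\medskip
{\bf Step 4.} Properties (L2) and (L3).

It is enough to prove (L2) when $v$ is exactly $J$ levels below $u$. Let $\xi\ge0$ be a vector with sum at most $5$ whose support, together with its neighbourhood, lies in a ball of radius $3J$. For an ordinary edge ending at $v'$, property (c) and the eigenvalue bound give
$$
\|\xi Q_{v'}\|_2\le\frac{50k}{\sqrt n}+\Big(\frac{5kc}{m}+\frac{5\ell}{\sqrt k}\Big)\|\xi\|_2\le\frac{50k}{\sqrt n}+k^{-1/3}\|\xi\|_2 .
$$
The same holds for $Q_{v'}\xi$. The matrix of a long edge has norm at most $\sqrt5$, by its row and column sums.

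No two long edges are consecutive, so each half of the path from $u$ to $v$ has at least $J/4$ ordinary edges. Therefore row $x$ of the product along the first half, and column $y$ of the product along the second half, have norm $O(k/\sqrt n+k^{-J/12})$. As $k^{-J/12}\le m^{-6}$, the Cauchy--Schwarz inequality gives (L2).

For (L3), suppose first that there is no long edge in the $j$ levels below $u$. If $j=1$ the sum is at most $5/k$, and if $j=2$ and $y=x$ it is zero, because the layers are edge--disjoint. Otherwise it is at most $5/k$ times the sum in \eqref{eq:green}, free leaves included.

If a long edge ends at a vertex $v_0$ in these levels, then $u$ lies in its segment, and the tree does not branch between $u$ and $v_0$. When $v_0$ is $j$ levels below $u$, the bound follows from (L1). Otherwise the sum is bounded by an average of the corresponding sums for $v_0$, which are covered by the first case.
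\end{proof}

\section{The decomposition}\label{sec:dec}

We first assemble the links of a layering into copies of $T$.

\begin{lemma}\label{lem:small}
If $\Delta(T)<m^{1-\alpha}$ then $T$ decomposes $G$.
\end{lemma}

\begin{proof}
Take the layering of Lemma \ref{lem:layers}. Let $b_v(y)$ be $5\mu/k$ times the number of links of $H_v$ with $y$ in the body. A vertex lies in at most $2m$ links. Hence, by (L2),
\begin{equation}\label{eq:far}
\begin{gathered}
B_{u,v}(x,y)\le b_v(y)\quad\text{if $v$ is more than $J$ levels below $u$},\\
\sum_vb_v(y)\le10m\mu/k\le1/k .
\end{gathered}
\end{equation}

We grow $n$ copies $\phi_1,\dots,\phi_n$ of $T$, one level of $\hat T$ at a time. At level $0$ we place their roots according to the weight of the root. Let $S_i^t$ be the vertex set of copy $i$ after level $t$, with $S_i^t=\emptyset$ for $t<0$.

For a tail $x$ of $H_v$, the {\it station} $(v,x)$ consists of the copies with $\phi_i(v^-)=x$ and the links of $H_v$ with tail $x$. If all links of the earlier levels have been used, there are $w_{v^-}(x)$ of each. We have to match them so that no copy repeats a vertex.

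If $n>m^{11}$, we define for $u$ at level $t$
$$
\delta_i(u,x)=\sum_{j=1}^{J+1}1000^j\sum_{v}B_{u,v}\big(x,S_i^{t+j-3J}\big),
$$
where $v$ runs over the descendants $j$ levels below $u$. This measures how likely the copy is to return soon to its old vertices. It depends only on the levels up to $t-2J+1$, and it vanishes at the root. If $n\le m^{11}$ we put $\delta_i=0$.

At level $t$, sample each pair (copy, link) of each station independently with probability $\ell/k$. The pair formed by copy $i$ and a link of $H_v$ is {\it bad} if
\begin{itemize}
\item the body of the link meets $S_i^{t-1}$, or
\item it meets the body of a link sampled for $i$ at another station, or
\item its head $y$ satisfies $\delta_i(v,y)>1$.
\end{itemize}
These conditions do not depend on the samples at the station itself. We will show that, for each copy and each link of a station, at most a tenth of its pairs are bad. We then impose the conclusion of Lemma \ref{lem:match}, with $F=E$, and use the resulting matchings. This keeps the copies injective, keeps $\delta_i(v,\phi_i(v))\le1$, and uses every link. So it proves the Lemma.

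For $n>m^{11}$ the samples of each level are chosen by Lemma \ref{lem:lll}. For $n\le m^{11}$ we keep them random and stop if an imposed property fails. By the union bound this has probability $o(1)$ over the whole construction.

The other properties that we impose all have the same form. Let $\chi\ge0$ be a function on the pairs of one level. Let $\bar\chi$ be obtained by averaging $\chi$ over the links of each station, and then summing over its copies and over all stations. By \eqref{eq:ch} we may impose
\begin{equation}\label{eq:test}
\sum_{\text{sampled pairs}}\chi\le2\ell\,(\bar\chi+\max\chi).
\end{equation}

\medskip
{\bf Step 1.} No copy is likely to visit a given vertex.

For $t<s$ let
$$
\Gamma_t(i,s,y)=\sum_{v\text{ at level }s}B_{u,v}(\phi_i(u),y),
$$
where $u$ denotes the ancestor of $v$ at level $t$. At each level $t\ge1$, and for $t<s\le t+J$, we impose
$$
\Gamma_t(i,s,y)\le2\ell\big(\Gamma_{t-1}(i,s,y)+O(\ell/k)\big).
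$$
This is an instance of \eqref{eq:test}, since by (L3) a single link contributes $O(\ell/k)$. We have $\Gamma_{s-J-1}(i,s,y)\le1/k$ for $s>J$ by \eqref{eq:far}, and $\Gamma_0(i,s,y)=O(\ell/k)$ for $s\le J$ by (L3). At most $J$ iterations give
\begin{equation}\label{eq:gamma}
\Gamma_{s-1}(i,s,y)\lesssim1/k .
\end{equation}

\medskip
{\bf Step 2.} Each copy is in few bad pairs.

Fix a station $(v,x)$ at level $t$ and put $\psi=B_v(x,\cdot)$. Then $\psi(V)\le3$ and $\max\psi=O(\ell/k)$. The proportion of links of the station whose body meets a set $S$ is at most $\psi(S)$. By \eqref{eq:test} and \eqref{eq:gamma} we may impose, at every level and for every copy $i$, that the bodies sampled for $i$ have total $\psi$--weight $\lesssim1/k$. Thus the last $3J$ levels, including the present one, make only a proportion $o(1)$ of the links bad for $i$. It remains to deal with $S_i^{t-3J}$ and with $\delta_i$.

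Suppose that $n>m^{11}$ and that $i$ belongs to the station. Then $\delta_i(v^-,x)\le1$, and the term $j=1$ gives $\psi(S_i^{t-3J})\le1/1000$. Shifting the index $j$, and using \eqref{eq:far} for the last term, we also get
$$
\sum_yQ_v(x,y)\,\delta_i(v,y)\le\frac{\delta_i(v^-,x)}{1000}+O(m^2\mu)\le\frac2{1000}.
$$
So at most a proportion $2/1000$ of the links have a head with $\delta_i(v,y)>1$, which suffices.

Suppose that $n\le m^{11}$. Fix any copy $i$. Let $X_s=\psi(S_i^s\setminus S_i^{s-1})$ if level $s$ is completed, and $X_s=0$ otherwise, so that $X_s\lesssim1/k$. Given the past, a link is sampled with at most $\ell$ times the probability it has under a uniform choice. Hence for $s>J$, by \eqref{eq:far}, the mean of $X_s$ conditioned on the levels up to $s-J-1$ is at most
$$
\ell^{J+1}\sum_{v'\text{ at level }s}\ \sum_y\psi(y)\,b_{v'}(y).
$$
The sum of these bounds over $s$ is $\lesssim1/k$. Apply the adapted form of \eqref{eq:ch} to each residue class of $s$ modulo $J+1$. With probability $1-o(1)$ we get $\sum_sX_s\lesssim1/k$ for all copies and all stations, which again suffices.

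\medskip
{\bf Step 3.} Each link is in few bad pairs.

Fix a station $(v,x)$ at level $t$ and a vertex $y$ in the body of one of its links, so that $y\ne x$. Let $a_s$ be the ancestor of $v$ at level $s$, with $a_t=v$, and put $s_0=\max\{0,t-1-J\}$. For a set $Z$ of copies and $s<t$ define
$$
C_s(Z)=\sum_{i\in Z}Q_{a_s,v^-}(\phi_i(a_s),x).
$$
Then $C_{t-1}(Z)$ counts the members of $Z$ in the station. On the set of all copies, $C_s$ takes the value $w_{v^-}(x)\le k$. We also note that, by (L1),
\begin{equation}\label{eq:yx}
k\,Q_{a_s,v^-}(y,x)=O(\ell).
\end{equation}

For $s\ge s_0$ let $Z_s$ be the set of copies with $y\in S_i^s$ or $\delta_i(v,y)>1$. This set is known after level $s$. Let $Y_s$ be the set of copies for which $y$ lies in a body sampled at level $s$ from a layer other than $H_{a_s}$. A body has at most three vertices, so it is enough to prove that $C_{t-1}(Z_{t-1}\cup Y_t)\lesssim1$.

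We first show that $C_{s_0}(Z_{s_0})\lesssim1$. If $t\le J$ then $Z_0$ consists of the copies rooted at $y$, and \eqref{eq:yx} applies. Otherwise (L2) gives $C_{s_0}(Z_{s_0})\le\mu|Z_{s_0}|$. Each vertex is in $O(m)$ copies, and consequently $\sum_i\delta_i(v,y)=O(m^2)$. Thus $|Z_{s_0}|$ is $O(m)$ if $n\le m^{11}$, and $O(m^2)$ otherwise. In both cases $\mu|Z_{s_0}|\le1$.

At each level $s$ with $s_0<s\le t$ we impose $C_{s-1}(Y_s)\lesssim1$. For this we apply \eqref{eq:test} to the function which equals $Q_{a_{s-1},v^-}(\phi_i(a_{s-1}),x)$ on the pairs of copy $i$ with $y$ in the body, and zero elsewhere. Here $\max\chi\le1$, and $\bar\chi\lesssim1$ by \eqref{eq:gamma}. If $s<t$ we also impose
$$
C_s(Z_{s-1}\cup Y_s)\le2\ell\big(C_{s-1}(Z_{s-1}\cup Y_s)+1\big).
$$
This is \eqref{eq:test} for the samples from $H_{a_s}$, which are independent of $Y_s$.

Any other member of $Z_s$ uses a link of $H_{a_s}$ with $y$ in its body. By (L1), there are $O(\ell)$ such links with any given head other than $y$. Since column sums are at most $5$, they contribute $O(\ell)$ to $C_s$. Those with head $y$ contribute $O(\ell)$ by \eqref{eq:yx}. Therefore $C_s(Z_s)\lesssim C_{s-1}(Z_{s-1})+1$. At most $J$ iterations complete the proof.
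\end{proof}

A vertex of $T$ with nearly linear degree cannot be represented many times at one vertex of $G$. However, it has many leaves close to it, and they will take the last edges.

\begin{lemma}\label{lem:large}
If $\Delta(T)\ge m^{1-\alpha}$ then $T$ decomposes $G$.
\end{lemma}

\begin{proof}
Recall that $c=m^{1-200\alpha}$, and put
$$
r=\lfloor m^{1-\alpha}/4\rfloor,\quad f=\lfloor m^{1-3\alpha}\rfloor,\quad\beta=m^{-2\alpha},\quad\theta=m^{-10\alpha},\quad p=m^{-1+11\alpha}.
$$
Root $T$ at a vertex of maximum degree. At least half of the branches at the root have at most $2m^\alpha$ edges. So we can choose $r$ {\it free} leaves of depth at most $2m^\alpha$ which either are all children of the root or have pairwise distinct parents.

The root forms round $0$. Going down level by level, we split the other nonfree vertices of each level into as few {\it rounds} as possible, each of size at most $m^{1-100\alpha}$. The free leaves form one more round, placed just after the deepest level containing one of them. Every vertex comes $O(m^{100\alpha})$ rounds after its parent, and $O(m^{100\alpha})$ rounds precede the free one.

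Set aside a union $F$ of $f$ edge--disjoint directed $2$--factors of $G$. Choose a subgraph $H$ of $G-F$ by keeping each edge with probability $\beta$. By \eqref{eq:mix} and Lemma \ref{lem:lll}, we may assume that its degrees are within $m^{2/3}$ of $h=2\beta(m-f)$, and that it has at least $\beta^3mn$ arcs from $A$ to $B$ whenever $|A|,|B|\ge\beta n$.

We grow $n$ copies $\phi_i$ in such a way that $i\mapsto\phi_i(v)$ is a bijection onto $V$ for every nonfree $v$. In the round of $v$ we draw an oriented graph $D_v$. Each edge of $G$ independently appears in it in each of the two directions with probability $p$, and is absent otherwise. Let $Y_i(v)$ be the outneighbourhood of $\phi_i(v^-)$ in $D_v$. For the root, let $Y_i(v)=\{\phi_i(v)\}$. We will always take $\phi_i(v)\in Y_i(v)$, but for the free leaves the choice is postponed to the end.

Let $U_i$ be the union of the sets $Y_i(v)$ drawn so far. We impose that all in-- and outdegrees of each $D_v$ are at most $4pm$. Then $|U_i|=O(m^{1+11\alpha})$, and each vertex lies in $O(m^{1+11\alpha})$ of the sets $U_i$.

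Let $X_i(u)$ be the set of vertices with at least $\theta m/10$ neighbours in $U_i$ just before the round of $u$. Any $t$ such neighbourhoods cover at least $t\theta m/10-t^2c$ vertices of $U_i$, so $|X_i(u)|=O(m^{21\alpha})$. By double counting, for each $u$ a vertex lies in $O(m^{1+21\alpha})$ of the sets $X_i(u)$.

An arc $xy$ with $x=\phi_i(v^-)$ is {\it bad} for $v$ if one of the following holds.
\begin{enumerate}
\item[(B1)] $y\in Y_i(w)$ for some $w\ne v$ in the same or an earlier round which is not a sibling of $v$.
\item[(B2)] $v$ is not free and $y\in X_i(v^-)$.
\item[(B3)] $v$ is not free and the edge $xy$ appears in $D_w$ for some $w\ne v$ in the same round.
\end{enumerate}
These conditions do not depend on $D_v$. If we use no bad arc and no edge twice, then every $\phi_i$ is injective. Indeed, siblings use different edges at the same vertex, and all other pairs are separated by (B1).

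\medskip
{\bf Step 1.} For each $v$, at most $\theta m$ bad arcs leave or enter any vertex.

Condition (B3) accounts for $O(m^{1-89\alpha})$ arcs at each vertex.

Consider the arcs leaving $x=\phi_i(u)$, where $u=v^-$. Condition (B2) accounts for $O(m^{21\alpha})$ of them. In each round, of size $\rho$ say, we impose by \eqref{eq:ch} that for all $i$ and $x$
$$
\sum_{w:\ \phi_i(w^-)\ne x}|Y_i(w)\cap N(x)|\le2p\rho c+\ell,
$$
the sum being over the round. So any $O(m^{100\alpha})$ rounds contribute $o(\theta m)$ arcs to (B1). This covers all rounds so far if $u$ is the root. Otherwise it covers the rounds from that of $u^-$ on, and the earlier ones contribute at most $\theta m/10$ arcs because $x\notin X_i(u^-)$.

For the entering arcs, let $x$ and $y$ be equal or adjacent. Let $Z$ be a set of $O(m^{1+21\alpha})$ copies which does not depend on $D_u$. By \eqref{eq:ch} we may impose that the number of $i\in Z$ for which $Y_i(u)$ meets $N(x)$ is at most
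\begin{equation}\label{eq:Z}
2p(c|Z|+2m)+\ell=O(m^{1-168\alpha}).
\end{equation}
We do this for the set of copies with $y\in X_i(u)\cup U_i$ just before the round of $u$. We also do it for the set of copies for which $Y_i(u')$ meets $N(y)$, for each $u'\ne u$ in the same or an earlier round. The second choice gives, for distinct embedded vertices $u,u'$,
\begin{equation}\label{eq:pair}
|\{i:\phi_i(u)\in N(x),\ \phi_i(u')\in N(y)\}|=O(m^{1-168\alpha}).
\end{equation}
By the codegree bound this also holds when $u=u'$ and $x\ne y$.

We claim that, during the $O(m^{100\alpha})$ rounds after that of an embedded vertex $u$,
\begin{equation}\label{eq:col}
|\{i:\phi_i(u)\in N(x),\ y\in Y_i(w)\text{ for some }w\}|=O(m^{1-89\alpha}),
\end{equation}
where the children of $u$ are not allowed as $w$ if $x=y$. The rounds before that of $u$ are covered by \eqref{eq:Z}. The round of $u$ contributes at most $4pm\cdot m^{1-100\alpha}$. For a later round of size $\rho$, we use \eqref{eq:pair} with $u'=w^-$ and \eqref{eq:ch} to impose a contribution $O(p\rho m^{1-168\alpha}+\ell)$. This proves the claim.

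Take $x=y$ and $u=v^-$. Then \eqref{eq:col} and \eqref{eq:Z} show that $o(\theta m)$ arcs entering $y$ satisfy (B1) or (B2).

\medskip
{\bf Step 2.} The free round.

We first ensure that, up to the end of this round, any two adjacent vertices $x,y$ lie together in $O(m^{1-78\alpha})$ of the sets $U_i$. In a round of size $\rho$, condition on the variables of the edges at $y$. This determines which copies have $y\in U_i$ at the end of the round. For each $w$ in the round, \eqref{eq:col} shows that $O(m^{1-89\alpha})$ of them have $\phi_i(w^-)\in N(x)\setminus\{y\}$, and each of these has $x\in Y_i(w)$ with probability $p$. The case $\phi_i(w^-)=y$ requires the arc $yx$, which we may assume to lie in at most $2p\rho+\ell$ of the graphs $D_w$. Treating $x$ and $y$ symmetrically, we impose that the round adds $O(p\rho m^{1-89\alpha}+\ell)$ sets containing both. Summing over the rounds gives the stated bound.

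It follows that each arc $xy$ is bad for at most $\theta m$ free leaves. If they are children of the root, no arc is bad at all. If they have distinct parents, then distinct free leaves correspond to distinct copies at $x$, and (B1) puts both $x$ and $y$ in $U_i$.

For each $x$ we now apply Lemma \ref{lem:match} to the set of free leaves, the set of all arcs leaving $x$, and the $f$ arcs of $F$ leaving $x$. A pair $(v,xy)$ is sampled if $xy\in D_v$. The bad pairs do not depend on the variables of this round at the edges incident with $x$, and $\theta m\le f/10$. So we may impose the following property.
\begin{enumerate}
\item[($*$)] Any $r$ arcs leaving $x$ which include those of $F$ can be matched with the free leaves, so that the arc of each $v$ lies in $D_v$ and is not bad for $v$.
\end{enumerate}

\medskip
{\bf Step 3.} The other rounds.

At the start of a round of size $\rho$, let $R$ be the graph of unused edges of $G-F$. Inductively, every edge of $T$ embedded so far has used a $2$--factor. Hence $R$ is regular, of degree $d\ge2(r-f)+2\rho$. Let $W$ be $2\theta mn$ plus the number of edges of $H$ already used. We maintain
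\begin{equation}\label{eq:W}
W\le2\theta mn\,(2m/d)^2,
\end{equation}
which implies $W=o(\beta^3mn)$.

Fix $v$ in the round. Call an arc {\it good} if its edge is in $R$ and it is not bad for $v$. We regard arcs as edges of a bipartite graph between tails and heads, and we impose two properties.
\begin{enumerate}
\item[(i)] Through the good arcs of $D_v$ outside $H$, every set of at most $\beta n$ tails, or heads, has at least as many neighbours as elements.
\item[(ii)] If at least $\theta mn$ good arcs outside $H$ go from $A$ to $B$, then one of them is in $D_v$. The same holds for good arcs in $H$.
\end{enumerate}
A minimal set $A$ violating (i) has a neighbourhood $B$ with $|B|<|A|$ and $A\cup B$ connected. By Step 1 and \eqref{eq:mix}, at least
$$
(d-h-m^{2/3}-\theta m-2\beta m-c)|A|\ge r|A|
$$
good arcs outside $H$ join $A$ to $V\setminus B$. The probability that none is in $D_v$ is $e^{-\Omega(pr|A|)}$. Each instance of (ii) fails with probability $e^{-\Omega(m^\alpha n)}$. Both bounds suffice for Lemma \ref{lem:lll}.

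Take a maximum matching of good arcs of $D_v$ outside $H$. By the defect form of Hall's theorem it misses $|A|-|B|$ tails, for some set $A$ with neighbourhood $B$. Comparing the degree sums of $A$ and $B$ in $R-H$, we see that this graph has at least
$$
(d-h)(|A|-|B|)-2m^{2/3}n-2(W-2\theta mn)
$$
arcs from $A$ to $V\setminus B$. By (ii) and Step 1 it has at most $2\theta mn$ of them. Hence $|A|-|B|\le4W/d$.

As long as the matching is not perfect, start from an unmatched tail and follow alternating paths whose new arcs are good arcs of $D_v$ outside $H$. By (i), we either augment the matching or reach more than $\beta n$ tails. In the same way, from an unmatched head we augment or reach more than $\beta n$ heads. There are at least $\beta^3mn-2W-\theta mn\ge\theta mn$ good arcs of $H$ from the first set to the second. By (ii) one of them is in $D_v$. So we can always augment at the cost of at most one new edge of $H$.

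We thus obtain a perfect matching with at most $4W/d$ edges of $H$, and it defines all the $\phi_i(v)$. As $D_v$ contains no opposite arcs, the edges used form a $2$--factor of $R$. By (B3) the $2$--factors of the round are edge--disjoint. The round multiplies $W$ by at most $1+4\rho/d\le(d/(d-2\rho))^2$, which preserves \eqref{eq:W}.

\medskip
{\bf Step 4.} The last edges.

After the last round the unused edges of $G-F$ form a $2(r-f)$--regular graph. Give it an Eulerian orientation and add $F$. Now $r$ arcs leave each vertex, and ($*$) assigns them to the free leaves. This completes $n$ edge--disjoint copies of $T$, which cover all $mn$ edges of $G$.
\end{proof}

\section{Proofs of the results}\label{sec:proofs}

{\bf Proof of Theorem \ref{thm:main}.} Decreasing $\eps$ weakens the hypotheses, so we may assume that $\eps\le1/10$. Lemma \ref{lem:small} applies if $\Delta(T)<m^{1-\alpha}$, and Lemma \ref{lem:large} applies otherwise. \qed

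\medskip

{\bf Proof of Corollary \ref{cor:random}.} We may assume that $\eps<1/2$. Put $d=2m$. A random $d$--regular graph with $3\le d\le n/2$ a.a.s. satisfies $\lambda(G)\le C\sqrt d$ for an absolute constant $C$, see \cite{BFSU,TY}. Thus $\lambda(G)\le m^{1-\eps/2}$ if $m_0$ is large.

The codegrees are bounded by the standard switching argument. Consider a $d$--regular graph containing a given set $S$ of at most $2d$ edges and a further edge $uv$. There are $nd-O(d^2)$ ways of replacing $uv$ and an edge $xy\notin S$ by two new edges $ux$ and $vy$. Each resulting graph arises in at most $d^2$ ways. Since $d=o(n)$, the probability of $uv$ given $S$ is at most $2d/n$. Therefore, with $t=\lceil m^{1-\eps/2}\rceil$, the expected number of copies of $K_{2,t}$ is at most
$$
n^2\binom nt\Big(\frac{2d}n\Big)^{2t}\le n^2\big(16e\,n^{-\eps/2}\big)^t .
$$
This tends to zero as $n\to\infty$ if $m_0$ is large. So a.a.s. Theorem \ref{thm:main} applies with $\eps/2$. \qed

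\medskip

{\bf Proof of Corollary \ref{cor:ram}.} Such a graph has $\lambda(G)\le2\sqrt{2m-1}$ and codegrees at most one. Apply Theorem \ref{thm:main} with $\eps=1/3$. \qed

\end{document}
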